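\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\vto}{\dashrightarrow}
\title[On embeddings between the groups $\Out(F_n)$]{On embeddings between outer automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F28, 20E08, 20F65.}
\keywords{Outer automorphism group, free group, finite index subgroup, rigidity}
\begin{document}

\begin{abstract}
Let $\Out(F_n)$ be the outer automorphism group of a free group of rank $n\ge 8$. We prove that every embedding of a finite index subgroup of $\Out(F_n)$ in $\Out(F_m)$, for arbitrary $m$, is obtained by restricting automorphisms to a finite index subgroup of $F_n$. Hence an embedding can exist only if $n-1$ divides $m-1$. In particular, $\Out(F_n)$ fails to embed in $\Out(F_m)$ for infinitely many $m$, which answers a question of Bridson and Vogtmann. For even $n$, the least $m>n$ such that $\Out(F_n)$ embeds in $\Out(F_m)$ is $2^n(n-1)+1$. For odd $n$ it is greater than this number.
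\end{abstract}
\maketitle

\section{Introduction}
Let $F_n$ be the free group of rank $n\ge 2$. We identify $g\in F_n$ with the inner automorphism $\ad_g\colon x\mapsto gxg^{-1}$, so that the \emph{outer automorphism group} is $\Out(F_n)=\Aut(F_n)/F_n$. A \emph{transvection} is an automorphism which multiplies one element of some basis by another one and fixes the rest of that basis.

While $\Aut(F_n)$ embeds in $\Aut(F_m)$ for all $m\ge n$, Khramtsov \cite{Kh} showed that $\Out(F_n)$ does not embed in $\Out(F_{n+1})$. It does embed in $\Out(F_m)$ if $m=r^n(n-1)+1$ with $r$ coprime to $n-1$. This is due to Bogopolski and Puga \cite{BP} for odd $r$, and to Bridson and Vogtmann \cite{BVab} in general. In the opposite direction, embeddings were excluded in \cite{BVab} for $8<n<m\le 2n-2$. Kielak \cite{Kie} proved that for $n\ge 6$ and $m\ne n$ every homomorphism $\Out(F_n)\to\Out(F_m)$ has finite image if $m<\binom n2$, or if $n$ is even and $m<\binom{n+1}2$ (see \cite{BKP} for a refinement). Thus the obstructions known to us reach only quadratic values of $m$, whereas the examples are exponential.

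These obstructions come from torsion and do not apply to finite index subgroups. For every $d\ge 1$, some finite index subgroup of $\Out(F_n)$ embeds in $\Out(F_{d(n-1)+1})$ \cite[Proposition 2.5]{BVab}. Farb and Handel \cite{FH} proved that for $m=n\ge 4$ all embeddings of finite index subgroups are conjugations; see also Horbez and Wade \cite{HW}.

\medskip

This paper is about the following problem of Bridson and Vogtmann \cite[Question 20]{BVq}.

\medskip

\emph{For which $m$ is there an embedding of $\Out(F_n)$ in $\Out(F_m)$? What is the least such $m>n$? Does every large enough $m$ have this property?}

\medskip

Here is a general source of embeddings. Let $\Delta$ be a finite index subgroup of $\Aut(F_n)$ and $K=\Delta\cap F_n$. The image of $\Delta$ in $\Out(F_n)$ is $\Gamma\cong\Delta/K$, and restriction to $K$ defines a homomorphism $\Gamma\to\Out(K)$. It is injective, because roots in $F_n$ are unique. If $K$ has index $d$ in $F_n$, then any isomorphism $K\cong F_m$, where $m=d(n-1)+1$, turns it into an embedding $\Gamma\to\Out(F_m)$. We call such embeddings \emph{standard}. Our main result says that there are no others.

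\begin{theorem}\label{ThmA}
Let $n\ge 8$ and $m\ge 2$, let $\Gamma$ be a finite index subgroup of $\Out(F_n)$, and let $\varphi\colon\Gamma\to\Out(F_m)$ be a homomorphism. Then either $\varphi$ is a standard embedding, or every transvection has a nontrivial power in $\ker\varphi$. In particular, if $\varphi$ is injective, then it is standard.
\end{theorem}

\begin{theorem}\label{ThmB}
Let $n\ge 8$ and $m\ge 2$.
\begin{enumerate}
\item Some finite index subgroup of $\Out(F_n)$ embeds in $\Out(F_m)$ if and only if $m=d(n-1)+1$ for an integer $d\ge 1$.
\item For such $m$, the whole of $\Out(F_n)$ embeds in $\Out(F_m)$ if and only if $\Aut(F_n)$ has a subgroup of index $d$ which maps onto $\Out(F_n)$.
\item In that case $d=1$ or $d\ge 2^n$. The value $d=2^n$ occurs if and only if $n$ is even.
\item If $m\ne n$ and $m<\binom{n-1}{\lfloor (n-1)/2\rfloor}-1$, then every homomorphism $\Out(F_n)\to\Out(F_m)$ has image of order at most $2$.
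\end{enumerate}
\end{theorem}

So for $n\ge 8$ the answer to the last question is negative, and for even $n$ the least $m$ is $2^n(n-1)+1$. For odd $n$ we do not find the exact minimum. It is $d(n-1)+1$ for some $d$ with $2^n<d\le p^n$, where $p$ is the least prime not dividing $n-1$. Nor do we decide, outside the range of (4), whether the second alternative in Theorem \ref{ThmA} forces the image to be finite.

The plan of the proof is taken from Szepietowski's classification \cite{Sz} of small permutation representations of mapping class groups of nonorientable surfaces, which builds on \cite{BGP}. One first identifies the restriction of an unknown homomorphism to a subgroup carried by a subsurface, and then uses smallness of centralisers to show that there is only one way to extend it. We use free factors in place of subsurfaces. In Theorem \ref{structure} we describe the restriction of $\varphi$ to the automorphisms which multiply the basis elements outside a free factor $A$ of rank $5$ by elements of $A$. It is encoded by a set of homomorphisms from finite index subgroups of $A$ to $F_m$. Nonabelian subgroups of $F_m$ have trivial centralisers, and we deduce in Lemma \ref{rigid} that these homomorphisms are determined by their restrictions to a free factor of rank $3$. This allows us to glue them in Lemma \ref{glue} into a set on which $F_n$ acts. Lemma \ref{tran} shows that the action is simply transitive, and Theorem \ref{ThmA} follows.

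\section{Preliminaries}
Throughout, $F=F_n$ with $n\ge 8$, and $H$ is a free group of finite rank at least $2$, regarded as a subgroup of $\Aut(H)$. We often use the following consequence of the triviality of centralisers.
\begin{itemize}
\item[(C)] Two automorphisms of $H$ which lie in the same outer class and agree on a nonabelian subgroup are equal.
\end{itemize}

\subsection{Virtual maps.}
A \emph{virtual map} $U\vto G$ between groups is a map defined on a finite index subgroup of $U$, two such maps being identified if they agree on a finite index subgroup. It is a \emph{virtual homomorphism} if it is represented by a homomorphism. A property holds \emph{virtually} if it holds on a finite index subgroup. The virtual maps $U\vto G$ form a group under pointwise multiplication, written by juxtaposition. Composition is written with $\circ$.

Since roots in $H$ are unique, two homomorphisms to $H$ which are equal as virtual maps agree wherever both are defined. We call a virtual homomorphism $U\vto H$ \emph{nonabelian} if its image is nonabelian. This does not depend on the representative.

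\begin{lemma}\label{free}
The nonabelian virtual homomorphisms $U\vto H$ form a basis of a free subgroup of the group of virtual maps.
\end{lemma}
\begin{proof}
Let $f_1,\dots,f_t$ be nonabelian with $f_i\ne f_{i+1}$, and suppose that $f_1^{e_1}\cdots f_t^{e_t}$ is trivial on a finite index subgroup $U_0$, where all $e_i\ne 0$. Clearly $t\ge 2$. Embed $H$ in $G=\mathrm{PSL}(2,\C)$. Then each $f_i(U_0)$ is Zariski dense. After shrinking $U_0$, the Zariski closure $Z$ of $(f_1,\dots,f_t)(U_0)$ in $G^t$ is connected, hence irreducible.

By Goursat's lemma, the projection of $Z$ to the coordinates $i,i+1$ is either $G^2$ or the graph of conjugation by some $g\in G$. In the second case $g\ne 1$, and a nontrivial unipotent element $x$ whose fixed point on the projective line is moved by $g$ does not commute with $gxg^{-1}$. So in both cases commutation of these two coordinates defines a proper closed subset of $Z$. Hence there is $u\in U_0$ such that $f_i(u)$ and $f_{i+1}(u)$ do not commute for any $i$. By Baumslag's lemma \cite{Bau}, a product of large powers of elements of a free group is nontrivial if no two consecutive elements commute. Evaluating at $u^N$ for large $N$ gives a contradiction.
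\end{proof}

\subsection{Two consequences of property (T).}
If $A$ is free of finite rank at least $4$, then $\Aut(A)$ has property (T) \cite{KNO,KKN,Nit}. Thus its finite index subgroups have finite abelianization and fix a point in every action on a tree. The determinant used below is the one studied by Morita \cite{Mor} for mapping class groups.

\begin{lemma}\label{T}
Let $A$ be free of finite rank at least $4$, and let $\Lambda$ be a finite index subgroup of $\Aut(A)$.
\begin{itemize}
\item[(a)] If a virtual homomorphism $\chi\colon A\vto\Z$ satisfies $\chi\circ\alpha=\pm\chi$ for all $\alpha\in\Lambda$, then $\chi=0$.
\item[(b)] If $f\colon A\vto H$ is a virtual homomorphism, and for each $\alpha\in\Lambda$ there is $\Phi\in\Aut(H)$ with $f\circ\alpha=\Phi\circ f$, then $f$ is trivial or nonabelian.
\item[(c)] Let a finite index subgroup $K$ of $A$ act on a simplicial tree without inversions, with translation length function $\ell\colon A\vto\Z$. If $\ell\circ\alpha=\ell$ for all $\alpha\in\Lambda$, then $K$ fixes a vertex.
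\end{itemize}
\end{lemma}
\begin{proof}
(a) We may assume that $\Lambda$ fixes $\chi$, and that $\chi$ is defined on a characteristic subgroup $K$ with basis $k_1,\dots,k_r$. For $\alpha\in\Lambda$, apply $k\mapsto t^{\chi(k)}$ to the Fox Jacobian of $\alpha|_K$. By the chain rule, the determinant of the resulting matrix is $\pm t^{j(\alpha)}$ for a homomorphism $j\colon\Lambda\to\Z$, which must vanish. For $\alpha=\ad_k$ with $k\in K\cap\Lambda$ the matrix is $t^{\chi(k)}I+uv^T$, where $u_i=1-t^{\chi(k_i)}$ and $v_i$ is the image of $\partial k/\partial k_i$. Since $v^Tu=1-t^{\chi(k)}$, we get $j(\ad_k)=(r-1)\chi(k)$. Hence $\chi=0$.

(b) Otherwise $f=z^\chi$, where $\chi\ne 0$ and $z$ generates a maximal cyclic subgroup. Each $\Phi$ sends $z$ to $z^{\pm1}$, contradicting (a).

(c) It suffices to show that $\ell=0$. We may assume that $K$ is characteristic. Since $\ell(k^N)=N\ell(k)$, the equality $\ell\circ\alpha=\ell$ holds on all of $K$. If the action fixes a point or an end, or preserves a line, then $\ell=|\chi|$ for a virtual homomorphism $\chi$, and (a) applies. Otherwise the action is irreducible. Two minimal irreducible actions with the same length function are related by a unique equivariant isometry \cite{CM}. Therefore $\Lambda$ acts on the minimal $K$-subtree, extending the action of $K\cap\Lambda$. This action has a fixed point, a contradiction.
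\end{proof}

\subsection{Transvections.}
Let $X$ be a basis of $F$ and $X^\pm=X\cup X^{-1}$. We call the elements of $X$ \emph{letters}, and a subgroup generated by letters an \emph{$X$-factor}. Let $A$ be an $X$-factor, $y\in X^\pm\backslash A$ and $w\in A$. Denote by $R_y(w)$ the automorphism which sends $y$ to $yw$ and fixes the letters other than $y^{\pm1}$. The maps $R_y\colon A\to\Aut(F)$ are homomorphisms, and their images generate a direct product
\[U_A=\prod_{y\in X^\pm\backslash A}R_y(A)\]
with projections $\pr_y\colon U_A\to A$. We let $\Aut(A)$ fix the letters outside $A$. It normalises $U_A$ and acts on it coordinatewise.

Let $y_1,\dots,y_j\in X^\pm\backslash A$ involve distinct letters, and let $\gamma$ send $y_i$ to $y_iy_1^{-1}$ for $i>1$ and fix the other letters. Then
\begin{equation}\label{conj}
\gamma R_{y_1}(w)\gamma^{-1}=R_{y_1}(w)\cdots R_{y_j}(w)\quad\textrm{for all }w\in A.
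\end{equation}
Relations of this kind are behind the nonlinearity of $\Aut(F_n)$ \cite{FP}. The next lemma adapts their use by Gersten \cite{Ger} and Bridson \cite{Bri} for translation lengths in CAT(0) spaces.

\begin{lemma}\label{PG}
Let $\varphi\colon\Aut(F)\vto\Out(H)$ be a virtual homomorphism and $A$ an $X$-factor of rank at most $n-3$. Then $\varphi(u)$ is polynomially growing for all $u\in U_A$ in the domain of $\varphi$.
\end{lemma}
\begin{proof}
We recall some facts from \cite[Section 3]{BFH1}. Each $\theta\in\Out(H)$ has a finite set $\cL(\theta)$ of attracting laminations, which is empty if and only if $\theta$ is polynomially growing, and $\cL(\theta^N)=\cL(\theta)$ for $N>0$. For an attracting lamination $\lambda$, the logarithm of the expansion factor is a homomorphism $\mu_\lambda\colon\mathrm{Stab}(\lambda)\to\mathbb{R}$, with $\mu_\lambda(\theta)>0$ if and only if $\lambda\in\cL(\theta)$. These objects are natural under conjugation. Thus
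\[q(\theta)=N^{-2}\sum_{\lambda\in\cL(\theta)\cup\cL(\theta^{-1})}\mu_\lambda(\theta^N)^2,\]
for $N$ sufficiently divisible, is a class function which vanishes exactly on the polynomially growing elements.

If $\theta_1,\dots,\theta_k$ commute and $\theta$ lies in the group they generate, then they permute $\cL(\theta)$. Additivity of $\mu_\lambda$ gives $\cL(\theta)\subseteq\bigcup_i\cL(\theta_i^{\pm1})$. So on this group $q$ is a sum of squares of finitely many homomorphisms, that is, a positive semidefinite quadratic form.

Let $G_0$ be the domain of $\varphi$. For $\gamma\in\Aut(F)$ and $N$ sufficiently divisible set
\[\bar q(\gamma)=N^{-2}\sum_{t\in G_0\backslash\Aut(F)}q(\varphi(t\gamma^Nt^{-1})).\]
This is a class function on $\Aut(F)$, and a positive semidefinite quadratic form on every finitely generated abelian subgroup. Let $a_i=R_{y_i}(w)$, where $y_1,y_2,y_3$ involve distinct letters outside $A$. Then
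\[\bar q(a_1a_2a_3)-\sum_{i<j}\bar q(a_ia_j)+\sum_i\bar q(a_i)=0.\]
By (\ref{conj}) all seven values are equal, so $\bar q(a_1)=0$. Every $u\in U_A$ is a product of commuting elements of the form $R_y(w)$. Hence $\bar q(u)=0$ and $q(\varphi(u))=0$.
\end{proof}

\section{Some outer actions of $A^k\rtimes\Aut(A)$.}
Let $U$ be a finitely generated normal subgroup of a group $P$ (possibly $P=U$), and let $\psi\colon P\vto\Out(H)$ be a virtual homomorphism. Let $E$ be the group of pairs $(p,\Phi)$, where $p$ is in the domain of $\psi$ and $\Phi\in\Aut(H)$ represents $\psi(p)$. It contains $H$ as a normal subgroup, and acts on virtual maps $s\colon U\vto\Aut(H)$ by
\[((p,\Phi)\cdot s)(u)=\Phi\, s(p^{-1}up)\,\Phi^{-1}.\]
We say that $s$ is \emph{stable} if its stabiliser in $E$ projects onto a finite index subgroup of $P$. This is the case if $s$ lies in an $E$-invariant set consisting of finitely many $H$-orbits.

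A \emph{lift} is a virtual homomorphism $s\colon U\vto\Aut(H)$ which projects to $\psi|_U$. We write $\hat s(u)=(u,s(u))\in E$. Note that $\hat s(u)$ fixes $s$. Define an oriented graph $\cG$ whose vertices are the lifts. Whenever $f\colon U\vto H$ is a nonabelian virtual homomorphism whose values are virtually centralised by $s$, the product $fs$ is a lift, and we draw an edge from $s$ to $fs$ \emph{labelled} by $f$. The group $E$ acts on $\cG$.

By Lemma \ref{free}, $\cG$ is a forest. By (C), an edge is determined by its label and $H$ acts freely on the edges. The stabiliser $H_s$ of a vertex $s$ consists of the elements virtually centralised by $s$, so it is nonabelian if $s$ is the origin of an edge. The element $\widehat{fs}(u)=f(u)\hat s(u)$ fixes both $s$ and $fs$. Since $H$ acts freely on the edges, we obtain:
\begin{itemize}
\item[($*$)] if $s'$ is a lift and $\hat s'$ virtually fixes an edge of $\cG$, then $s'$ is the terminal vertex of that edge.
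\end{itemize}

\begin{lemma}\label{unique}
At most one component of $\cG$ is $H$-invariant.
\end{lemma}
\begin{proof}
An $H$-invariant component either has an edge or is a vertex fixed by $H$. So it contains a lift $s$ centralising a finitely generated nonabelian subgroup $H_1$. We show that $s$ lies in every $H$-invariant component $\cG_1$. If $s_0\in\cG_1$, then $\hat s(u)\in H\hat s_0(u)$, so $\hat s$ virtually preserves $\cG_1$.

Suppose that $h\in H_1$ is hyperbolic in $\cG_1$. Then $\hat s$ acts by translations on its axis. For a suitable $\tau\colon U\vto\Z$, the lift $h^{\tau}s$ fixes the axis pointwise, contradicting ($*$). Hence $H_1$ fixes a vertex of $\cG_1$, and this vertex equals $s$ by (C).
\end{proof}

We call $\psi|_U$ \emph{tame} if $\cG$ has an $H$-invariant component. In this case $T(\psi|_U)$ denotes the minimal $H$-invariant subtree of that component, and the labels of its edges are called the \emph{labels of $\psi|_U$}. This tree is $E$-invariant and has finitely many $H$-orbits of edges, so all labels are stable. Since edge stabilisers are trivial, it contains every vertex $s$ of the component with $H_s\ne 1$. If there are no labels, then $\psi|_U$ is virtually trivial.

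\begin{lemma}\label{restr}
Let $\psi\colon U\vto\Out(H)$ be tame and let $\delta\colon U'\to U$ be a homomorphism of finitely generated groups. Suppose that $f\circ\delta$ is trivial or nonabelian for every label $f$ of $\psi$. Then $\psi\circ\delta$ is tame, and $s\mapsto s\circ\delta$ maps $T(\psi)$ onto $T(\psi\circ\delta)$. The labels of $\psi\circ\delta$ are the nontrivial maps $f\circ\delta$.
\end{lemma}
\begin{proof}
Each edge of $T(\psi)$ is sent to a vertex or to an edge. The image is connected and $H$-invariant, so $\psi\circ\delta$ is tame and the image contains $T'=T(\psi\circ\delta)$. Let $s$ be a vertex of $T(\psi)$. If $H_s\ne 1$, then $s\circ\delta\in T'$. Otherwise $s$ is not the origin of any edge, so by minimality $s=f_1s_1=f_2s_2$ for two edges with distinct origins $s_1,s_2$. Both $s_i\circ\delta$ lie in $T'$. If some $f_i\circ\delta$ is trivial, we are done. If not, then $f_1\circ\delta\ne f_2\circ\delta$, because $H_{s_1}\cap H_{s_2}=1$. So $s\circ\delta$ lies between $s_1\circ\delta$ and $s_2\circ\delta$, and hence in $T'$.
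\end{proof}

For the rest of this section $A$ is free of finite rank at least $4$, $U=A^k$ and $P=U\rtimes\Aut(A)$. By (b) of Lemma \ref{T}, applied to each factor, every stable virtual homomorphism $U\vto H$ is trivial or nonabelian.

\begin{theorem}\label{structure}
Let $\psi\colon P\vto\Out(H)$ be a virtual homomorphism whose values on $U$ are polynomially growing. Then $\psi|_U$ is tame.
\end{theorem}

Two lemmas are needed for the proof.

\begin{lemma}\label{stable}
If $\psi|_U$ is tame, then every stable lift lies in the $H$-invariant component $\cG_1$.
\end{lemma}
\begin{proof}
Suppose that $s\notin\cG_1$ is a stable lift. If $(p,\Phi)$ fixes $s$, then it virtually conjugates $\hat s(u)$ to $\hat s(pup^{-1})$. So the translation length of $\hat s(u)$ on $\cG_1$ satisfies the hypothesis of (c) of Lemma \ref{T} on each factor of $U$. Since the factors commute, $\hat s$ virtually fixes a vertex $s_1\in\cG_1$. Then $s=fs_1$ with $f\colon U\vto H_{s_1}$. The group $H_{s_1}$ is a free factor of $H$, so it is finitely generated and virtually centralised by $s_1$. Therefore $f$ is a virtual homomorphism.

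By ($*$), $s_1$ is the only vertex of $\cG_1$ virtually fixed by $\hat s$. So the stabiliser of $s$ in $E$ fixes $s_1$, and $f$ is stable. Hence $f$ is trivial or nonabelian, and in both cases $s\in\cG_1$.
\end{proof}

For a finite index subgroup $U_0$ of $U$ in the domain of $\psi$, let $E_0$ be its preimage in $E$. Call a simplicial tree $S$ \emph{admissible} if some $E_0$ acts on it, and $H$ acts minimally, with trivial edge stabilisers and without a fixed point. We always shrink $U_0$ so that $E_0$ acts trivially on the finite graph $H\backslash S$. Then the stabiliser in $E_0$ of an edge $e$ is $\hat s_e(U_0)$ for a lift $s_e$. We write $H_v$ for the stabiliser in $H$ of a vertex $v$. The next lemma is a variant of a construction of Guirardel and Horbez \cite{GH}, who organise the maximal invariant free splittings into a deformation space. We give a direct proof.

\begin{lemma}\label{canon}
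If there is an admissible tree, then there is one for which the set of pairs $(H_v,s_e)$, where $H_v\ne 1$ and $e$ is an edge at $v$, is $E$-invariant.
\end{lemma}
\begin{proof}
Let $S$ and $S'$ be admissible, with the same $U_0$, and let $e$ be an edge of $S$. We claim that $\hat s_e(U_0)$ fixes a vertex of $S'$. If not, some $g\in\hat s_e(U_0)$ is hyperbolic in $S'$.

Each edge of $S$ or $S'$ divides the Cantor set $\partial H$ into two nonempty clopen sets, its \emph{sides}, and this is $E_0$-equivariant. Let $Z$ be the forward side of an edge on the axis of $g$. The sets $Z_i=g^iZ$ decrease, and $Z_i=h_iZ$ for pairwise distinct $h_i\in H$. Hence, as $|i|\to\infty$, the smaller of the diameters of $Z_i$ and $\partial H\backslash Z_i$ tends to $0$. By monotonicity the small set is $Z_i$ as $i\to\infty$, and its complement as $i\to-\infty$. A small enough set lies in one side of $e$, and $g$ preserves both sides of $e$. Therefore each of $Z$ and $\partial H\backslash Z$ lies in one side of $e$. So $Z$ is a side of $e$ and $Z_i=Z$ for all $i$, a contradiction. This proves the claim.

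Chains of free factor systems of $H$ have bounded length, so we can choose an admissible $S$ whose set of elliptic elements of $H$ is minimal under inclusion. Then each $H_v$ fixes a vertex in every admissible $S'$. Indeed, otherwise the minimal $H_v$-subtree of $S'$ is invariant under the stabiliser of $v$ in $E_0$, and by the claim it contains a vertex fixed by $\hat s_e(U_0)$ for each edge $e$ at $v$. Equivariantly replace $v$ by this subtree, attaching the edges at such vertices. The minimal $H$-subtree of the result is admissible and has fewer elliptic elements.

Now let $S'$ be $S$ with the action twisted by conjugation by an element of $E$. It has the same minimality property, so $S$ and $S'$ have the same nontrivial groups $H_v$. The stabiliser in $E_0$ of a vertex $v$ of $S$ fixes a vertex of $S'$. If $H_v=1$, this is the claim. Otherwise it normalises $H_v$, which fixes a unique vertex of $S'$. So there is an $E_0$-equivariant map $S\to S'$ sending edges to paths, and it is onto by minimality. Every edge $e'$ of $S'$ lies in the image of some $e$, and then $s_{e'}=s_e$. By symmetry, $S$ and $S'$ have the same lifts $s_e$.

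Finally, if $s_e$ virtually normalises $H_v\ne1$, then $\hat s_e$ virtually fixes $v$ and the path from $v$ to $e$. So the pairs in the statement are exactly the pairs $(H_v,s_e)$ such that $s_e$ virtually normalises $H_v\ne 1$. They are the same for $S$ and $S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}.]
We use induction on the rank of $H$. A polynomially growing outer automorphism acting trivially on $H_1(H,\Z/3)$ is unipotent \cite{BFH1}. By the Kolchin theorem of Bestvina, Feighn and Handel \cite{BFH2}, a finitely generated group of such outer automorphisms preserves a nontrivial free splitting. So there is an admissible tree. Take $S$ as in Lemma \ref{canon}. It suffices to show that $s_e$ and $s_{e'}$ lie in the same component of $\cG$ whenever $e$ and $e'$ share a vertex $v$. For then all the lifts $s_e$ lie in one component, which is $H$-invariant.

We have $s_{e'}=fs_e$ for a virtual map $f\colon U\vto H_v$, so we may assume $H_v\ne 1$. The pairs of Lemma \ref{canon} form finitely many $H$-orbits. Hence the normaliser $E_v$ of $H_v$ in $E$ projects onto a finite index subgroup of $P$. It permutes the lifts of the edges at $v$, which form finitely many $H_v$-orbits.

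If $H_v$ is cyclic, then these lifts virtually centralise it, so there are finitely many of them. Thus $f$ is a stable virtual homomorphism with abelian image, and $s_{e'}=s_e$.

Suppose that $H_v$ is nonabelian. It is a proper free factor, so $E_v\cap H=H_v$ and restriction defines $\psi_v\colon P\vto\Out(H_v)$. Its values on $U$ are polynomially growing, so $\psi_v|_U$ is tame by induction. The restrictions of $s_e$ and $s_{e'}$ to $H_v$ are stable lifts of $\psi_v|_U$. By Lemma \ref{stable} they are joined by a path in the graph of lifts of $\psi_v|_U$. Each such lift extends uniquely to a lift of $\psi|_U$, and this carries the path to a path from $s_e$ to $s_{e'}$ in $\cG$.
\end{proof}

\section{Proofs of the main results}
Let $\varphi\colon\Aut(F)\vto\Out(H)$ be a virtual homomorphism, and let $A$ be an $X$-factor of rank $5$. By Lemma \ref{PG} and Theorem \ref{structure}, $\varphi|_{U_A}$ is tame. This is where we need $n\ge 8$. Set $T_A=T(\varphi|_{U_A})$. A label is nonabelian on some factor of $U_A$, and hence trivial on the others. So it has the form $f\circ\pr_y$ with $f\colon A\vto H$. Since labels are stable, $f$ is \emph{compatible} in the following sense: for each $\alpha$ in a finite index subgroup of $\Aut(A)$, there is $\Phi$ representing $\varphi(\alpha)$ with $f\circ\alpha=\Phi\circ f$.

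We call a virtual homomorphism from a free group to $H$ \emph{active} if it kills no nontrivial power of a primitive element.

\begin{lemma}\label{rigid}
Let $f,f'\colon A\vto H$ be compatible.
\begin{itemize}
\item[(a)] If $f$ is not active, then it is trivial on every proper free factor of $A$.
\item[(b)] If $f$ is active, then it is nonabelian on every free factor of rank $2$.
\item[(c)] If $f$ and $f'$ are active and agree on a free factor of rank $3$, then $f=f'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $f$ and $f'$ be defined on a characteristic subgroup $K$ of $A$ of index $N$. If $f\circ\alpha=\Phi\circ f$, $g\in A$ and $g\alpha(g)^{-1}\in K$, then
\begin{equation}\label{shift}
f\circ\ad_g\circ\alpha=\ad_{f(g\alpha(g)^{-1})}\circ\Phi\circ f\circ\ad_g.
\end{equation}
So $f\circ\ad_g$ is compatible. Fix a basis of $A$ and an element $b$ of it, and let $C$ be generated by the other four elements. By (b) of Lemma \ref{T}, each $f_i=(f\circ\ad_{b^i})|_C$ is trivial or nonabelian. Note that $f_N$ is the conjugate of $f|_C$ by $f(b^N)$.

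For $w$ in a finite index subgroup of $C$, let $\Phi_w$ correspond to the automorphism of $A$ which fixes $C$ and sends $b$ to $bw$. Then $\Phi_w$ fixes $f(K\cap C)$ pointwise, and
\begin{equation}\label{word}
\Phi_w(f(b^N))=f((bw)^N)=f_1(w)\cdots f_N(w)f(b^N).
\end{equation}

(a) If $f(b^N)=1$, then $f_1\cdots f_N=1$. By Lemma \ref{free} all $f_i$ are trivial, so $f|_C$ is trivial. In particular, if $f$ kills a power of one element of a basis, then it kills powers of all of them. Any two bases are joined by a sequence of Nielsen moves, each of which keeps some element. So $f(b^N)=1$ for every primitive $b$, and (a) follows.

(b) Now all $f_i$ are nontrivial, hence nonabelian. Suppose that $c$ is another element of the basis and that $z=f(c^N)$ commutes with $f(b^N)$. Applying $\Phi_w$, we see from (\ref{word}) that $z$ commutes with $f_1\cdots f_N$. Lemma \ref{free} gives $zf_1z^{-1}=f_1$, so $z=1$, a contradiction.

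(c) Suppose that $f$ and $f'$ agree on the subgroup generated by three elements $b,c,c'$ of a basis. Define $f'_i$ and $\Phi'_w$ using $f'$. Both $\Phi_w$ and $\Phi'_w$ fix $f(K\cap\langle c,c'\rangle)$ pointwise, so they are equal by (b) and (C). By (\ref{word}) we have $f_1\cdots f_N=f'_1\cdots f'_N$. Lemma \ref{free} gives $f_N=f'_N$, that is, $f|_C=f'|_C$. Repeating this argument, we see that $f$ and $f'$ agree on the subgroup generated by any four elements of the basis. A Nielsen move keeps three elements, so they agree on all proper free factors. Hence they agree on the normal subgroup $M$ generated by the $N$-th powers of primitive elements. For $k\in K$, the element $f(k)^{-1}f'(k)$ centralises the nonabelian group $f(M)$, so it is trivial.
\end{proof}

Let $D$ be an $X$-factor of rank $3$, $4$ or $5$ and $y\in X^\pm\backslash D$. Choose an $X$-factor $A\supseteq D$ of rank $5$ with $y\notin A$. By Lemmas \ref{rigid} and \ref{restr}, $\varphi\circ R_y\colon D\vto\Out(H)$ is tame. Let $V_y(D)$ be the set of its active labels. The group $H$ acts freely on this set, with finitely many orbits. We write $h\cdot f=\ad_h\circ f$ and $f\cdot g=f\circ\ad_g$.

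\begin{lemma}\label{local}
\begin{itemize}
\item[(a)] The set $V(D)=V_y(D)$ does not depend on $y$.
\item[(b)] If $D'\subseteq D$ is an $X$-factor of rank at least $3$, then restriction is a bijection $V(D)\to V(D')$.
\item[(c)] If a basis $X'$ is obtained from $X$ by multiplying one letter by another one or its inverse, and $D$ is also an $X'$-factor, then both bases give the same set $V(D)$.
\item[(d)] $V(D)\cdot g=V(D)$ for $g\in D$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemmas \ref{rigid} and \ref{restr}, restriction $V_y(A)\to V_y(D)$ is a bijection. This gives (b) for a fixed $y$. It also reduces (a) to the case $D=A$, because $A$ can be chosen to avoid any two letters outside $D$.

Let $y,z$ involve distinct letters outside $A$. By Lemma \ref{restr}, the set of active labels of $\varphi\circ(R_yR_z)$ is $V_y(A)\cup V_z(A)$. The same applies to each virtual homomorphism $\varphi^t(\gamma)=\varphi(t\gamma t^{-1})$, where $t\in\Aut(F)$. Let $G_0$ be the domain of $\varphi$. For $\delta\in\{R_y,R_z,R_yR_z\}$, add up over $t\in G_0\backslash\Aut(F)$ the numbers of $H$-orbits of active labels of $\varphi^t\circ\delta$. Conjugating $\delta$ permutes the summands, so by (\ref{conj}) the three sums are equal. Hence $V_y(A)=V_y(A)\cup V_z(A)=V_z(A)$. Since also $V_{y^{-1}}(A)=V_z(A)$, we obtain (a).

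For (c), choose a letter $z\notin D$ different from the two letters involved. Then $R_z$ is the same map for both bases. For (d), let $g\in D$ be a letter and let $X'$ be obtained by replacing $y$ with $yg$. The automorphism $R_{yg}(w)$ defined by $X'$ equals $R_y(gwg^{-1})$. So $X'$ gives the set $V(D)\cdot g$, and (c) applies.
\end{proof}

\begin{lemma}\label{glue}
There is a set $V$ of virtual homomorphisms $F\vto H$ with the following properties.
\begin{itemize}
\item[(a)] Restriction $V\to V(D)$ is a bijection for every basis $X$ and every $X$-factor $D$ of rank $3$, $4$ or $5$.
\item[(b)] $V\cdot g=V$ for $g\in F$.
\item[(c)] $\Phi\circ V\circ\gamma^{-1}=V$ whenever $\Phi$ represents $\varphi(\gamma)$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $X$ and an $X$-factor $B$ of rank $3$. Let each letter $x$ act on $V(B)$ through the bijection $V(\langle B,x\rangle)\to V(B)$. Since $F$ is free, this defines a right action of $F$, which commutes with the free action of $H$. For every $X$-factor $D\supseteq B$ of rank at most $5$, the bijection $V(D)\to V(B)$ is $D$-equivariant, as one checks on each letter.

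For $v\in V(B)$ define $f_v$ by $v\cdot k=f_v(k)\cdot v$, for $k$ in the stabiliser of the orbit $H\cdot v$. This is a virtual homomorphism $F\vto H$, and $f_{h\cdot v\cdot g}=h\cdot f_v\cdot g$. Every virtual homomorphism $f$ satisfies $f\cdot k=f(k)\cdot f$ for $k$ in its domain. So for $D\supseteq B$, the restriction $f_v|_D$ is the element of $V(D)$ corresponding to $v$. Set $V=\{f_v\,|\,v\in V(B)\}$. Then (b) holds, and so does (a) for $X$-factors containing $B$.

Suppose that $B'$ is another $X$-factor of rank $3$ and $\langle B,B'\rangle$ has rank $4$. The bijection $V(B)\to V(B')$ through $V(\langle B,B'\rangle)$ commutes with $H$. It also commutes with each letter $x$, because it factors through $V(\langle B,B',x\rangle)$. It follows that $V$ does not depend on $B$.

Inverting letters does not change $V$. Let $X'$ be obtained by multiplying a letter $x$ by another letter $x'$ or its inverse, and choose $B$ containing neither. The subgroups $\langle B,x,x'\rangle$ and $\langle B,z\rangle$, for letters $z\ne x$, are factors for both bases and generate $F$. By (c) of Lemma \ref{local}, each of them acts on $V(B)$ in the same way for both bases. Hence $V$ does not depend on $X$, which proves (a). Finally, conjugation by $\gamma$ takes $R_y(w)$ to the automorphism $R_{\gamma(y)}(\gamma(w))$ defined by the basis $\gamma(X)$. So the construction applied to $\gamma(X)$ yields $\Phi\circ V\circ\gamma^{-1}$, which proves (c).
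\end{proof}

\begin{lemma}\label{tran}
If $\varphi$ is trivial on inner automorphisms and $V\ne\emptyset$, then $F$ acts simply transitively on $V$.
\end{lemma}
\begin{proof}
Let $Y$ be the barycentric subdivision of the graph with vertex set $V$ and an edge from $f$ to $f\cdot x$ for every $f\in V$ and $x\in X$. We have to show that $Y$ is a tree. The edges of $Y$ are indexed by pairs $(f,y)\in V\times X^\pm$, where $(f,y)$ joins $f$ to the midpoint of the edge leading to $f\cdot y^{-1}$. The other edge at this midpoint is $(f\cdot y^{-1},y^{-1})$.

\medskip

\noindent{\bf Step 1: maps to trees.} The group $H$ acts freely on $V$ with finitely many orbits. So by (c) of Lemma \ref{glue}, for each $f\in V$ there is a unique virtual homomorphism $\sigma_f\colon\Aut(F)\vto\Aut(H)$ lifting $\varphi$ such that $\sigma_f(\gamma)\circ f=f\circ\gamma$. As in (\ref{shift}),
\begin{equation}\label{sigma}
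\sigma_{f\cdot g}(\gamma)=f(g\gamma(g)^{-1})\,\sigma_f(\gamma).
\end{equation}
For an $X$-factor $A$ of rank $5$ set $\pi_A(f)=\sigma_f|_{U_A}$. This lift centralises the image of $f|_A$. Hence, for each $y\notin A$, it is the origin of the edge of $T_A$ labelled by $f\circ\pr_y$. By (\ref{sigma}) we have $\pi_A(f\cdot g)=\pi_A(f)$ for $g\in A$. For $y\notin A$ and $u\in U_A$ we have $u(y)=\pr_{y^{-1}}(u)^{-1}\,y\,\pr_y(u)$. So for $f'=f\cdot y^{-1}$, formula (\ref{sigma}) gives
\[(f'\circ\pr_{y^{-1}})\,\pi_A(f')=(f\circ\pr_y)\,\pi_A(f).\]
Therefore $\pi_A$ extends to an $H$-equivariant map $Y\to T_A$. It collapses the edges $(f,y)$ with $y\in A$. It maps the other edges bijectively onto the edges of $T_A$ labelled by $f\circ\pr_y$ with $f$ active.

\medskip

\noindent{\bf Step 2: walls.} Let $\varepsilon=(f,y)$ and $y\notin A$. The edge $\pi_A(\varepsilon)$ cuts $T_A$ in two, and so divides the vertices of $Y$ into two classes. We call this partition the \emph{wall} of $\varepsilon$. The only edge of $Y$ joining the two classes is $\varepsilon$. In particular, $Y$ is a forest.

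The wall does not depend on $A$. It is enough to check this on $V$, and for two factors $A,A'$ whose intersection $D$ has rank $4$. By Lemmas \ref{restr} and \ref{rigid}, both $T_A$ and $T_{A'}$ map onto $T(\varphi\circ R_y|_D)$. Each map is bijective on the edges coming from $V\times\{y\}$ and collapses all the others. The two resulting maps from $V$ to this tree coincide, which gives the assertion.

For vertices $p,q$ of $Y$, let $d(p,q)$ be the number of edges whose walls separate them. It is finite, as there are finitely many trees $T_A$. Suppose that the wall of $\varepsilon$ separates $p$ from $q$, and let $p',q'$ be the ends of $\varepsilon$ on the respective sides. For any other edge $\varepsilon'$ there is $A$ such that $\pi_A$ collapses neither $\varepsilon$ nor $\varepsilon'$, and $\pi_A(\varepsilon)$ lies on the geodesic from $\pi_A(p)$ to $\pi_A(q)$. Counting the contribution of each $\varepsilon'$ in such a tree, we get
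\[d(p,q)=d(p,p')+1+d(q',q).\]
By induction on $d(p,q)$, it remains to show that if $d(p,q)=0$, then $p$ and $q$ lie in the same component of $Y$.

\medskip

\noindent{\bf Step 3: the case $d(p,q)=0$.} Let $a$ be a letter and let $N$ be sufficiently divisible. We have $\ad_{a^N}=\prod_yR_y(a^{-N})$, where $y$ runs through $X^\pm\backslash\{a^{\pm1}\}$ in a fixed order. For each such $y$ choose an $X$-factor $A_y$ of rank $5$ containing $a$ but not $y$, and set
\[h_a(p)=\prod_y\pi_{A_y}(p)(R_y(a^{-N})).\]
The vertices $\pi_{A_y}(p)$ and $\pi_{A_y}(q)$ are joined by edges labelled by maps $f\circ\pr_z$ with $f$ not active. By (a) of Lemma \ref{rigid}, $h_a(p)=h_a(q)$.

For $f\in V$ we have $h_a(f)=\sigma_f(\ad_{a^N})$. This automorphism is inner by hypothesis, so it equals $f(a^N)\ne1$ by (C). Consider the midpoint joined to $f$ by the edge $(f,z)$. If $z=a^{\pm1}$, then all $\pi_{A_y}$ collapse this edge, and $h_a$ takes the value $f(a^N)$ at the midpoint. Otherwise, on passing from $f$ to the midpoint, the factor with $y=z$ is multiplied by $f(a^{-N})$ and the other factors do not change. All factors centralise $f(a^N)$, so $h_a$ takes the value $1$ there.

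Choose $a$ with $h=h_a(p)\ne1$. By the last paragraph there are $f,f'\in V$, in the components of $p$ and $q$ respectively, with $f(a^N)=f'(a^N)=h$. Since $f\cdot a^N=h\cdot f$ and $H$ acts freely, the vertices $f\cdot a^i$ span a line in $Y$ translated by $h$. The same holds for $f'$. If $a\notin A$, then $\pi_A$ maps both lines onto the axis of $h$ in $T_A$. As $\pi_A$ is injective on the edges which it does not collapse, the two lines coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}.]
Set $H=F_m$ and regard $\varphi$ as a homomorphism on the preimage $G_0$ of $\Gamma$ in $\Aut(F)$. Suppose that some transvection has no nontrivial power in $\ker\varphi$. Then for suitable $X$, $y$ and $B$ of rank $3$, the map $\varphi\circ R_y|_B$ is not virtually trivial. So it has a label, which is active by Lemmas \ref{restr} and \ref{rigid}. Thus $V\ne\emptyset$.

Take $f\in V$ and let $K$ be the stabiliser in $F$ of the orbit $H\cdot f$. It has finite index, and $f\cdot k=f(k)\cdot f$ defines a representative $f\colon K\to H$. By Lemma \ref{tran} it is an isomorphism. Let $\Delta$ be the group of those $\gamma\in G_0$ for which $f\circ\gamma=\Phi\circ f$ as virtual maps, for some $\Phi$ representing $\varphi(\gamma)$. By (c) of Lemma \ref{glue} and transitivity, $\Delta F=G_0$. By the definition of $K$ we have $\Delta\cap F=K$. In particular, $\Delta$ has finite index and preserves $K$, and the equality $f\circ\gamma=\Phi\circ f$ holds on all of $K$. So $\varphi$ is the standard embedding given by $\Delta$ and $f$.
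\end{proof}

For Theorem \ref{ThmB} we need one more lemma. Its proof again consists in restricting to a free factor and looking at the centraliser.

\begin{lemma}\label{dim}
Let $k\ge 3$ and let $W\ne 0$ be a finite dimensional complex representation of $F_k\rtimes\Aut(F_k)$ with finite image, in which $[F_k,F_k]$ fixes no nonzero vector. Then $\dim W\ge 2^k$.
\end{lemma}
\begin{proof}
Write $F_k=A*\langle y\rangle$, $R=R_y$ and $L=R_{y^{-1}}$. Let $\epsilon$ fix $A$ and invert $y$. The groups $A$, $R(A)$ and $L(A)$ commute with each other. The involution $\epsilon$ interchanges the last two and centralises $A\rtimes\Aut(A)$. Let $W=W_1\oplus W_2$, where $W_1$ is the fixed space of $[A,A]$ and $W_2$ is its $[A,A]$-invariant complement. All the groups just listed preserve this decomposition.

If two elements of a basis of $F_k$ commuted on $W$, then all such pairs would, contrary to the hypothesis. So some $w\in[A,A]$ acts nontrivially on $W_2$. We have $y^{-1}R(w)y=wR(w)$, so $R(w)$ and $wR(w)$ have the same trace on $W$. They agree on $W_1$, and hence have the same trace on $W_2$. If $R(w)$ were trivial on $W_2$, then $w$ would have trace $\dim W_2$ there, which is impossible. Thus $R(A)$ has nonabelian image on $W_2$. It follows that $\epsilon$ is not a scalar on $W_2$, for otherwise $R=L$ on $W_2$.

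If $k>3$, then both eigenspaces of $\epsilon$ on $W_2$ satisfy the hypothesis for $k-1$, and we conclude by induction. Let $k=3$. As a representation of $A\times R(A)\times L(A)$, the space $W_2$ has an irreducible summand $\sigma\otimes\rho\otimes\lambda$ with $\dim\sigma\ge 2$ and $\dim\rho\ge 2$. Either $\dim\lambda\ge 2$, or $\epsilon$ takes this summand to the nonisomorphic summand $\sigma\otimes\lambda\otimes\rho$. In both cases $\dim W_2\ge 8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}.]
Assertion (1) follows from Theorem \ref{ThmA} and \cite[Proposition 2.5]{BVab}, quoted in the introduction. Assertion (2) follows from Theorem \ref{ThmA}, because $[\Aut(F):\Delta]=[F:\Delta\cap F]$ when $\Delta F=\Aut(F)$.

(3) Let $\Delta$ be as in (2), with $d>1$, and $K=\Delta\cap F$. The group $F$ acts transitively on $\Omega=\Aut(F)/\Delta$. Suppose that its image is nonabelian. Let $F\rtimes\Aut(F)$ act on $\C[\Omega]$ through $(g,\gamma)\mapsto\ad_g\circ\gamma$. Lemma \ref{dim} applies to the orthogonal complement of the vectors fixed by $[F,F]$. Since the constants are fixed, $d>2^n$.

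If the image is abelian, then $K$ is the kernel of the action of $F$, so it is characteristic and $F/K=(\Z/r)^n$ for some $r\ge 2$. Thus $d\ge 2^n$. The value $2^n$ occurs if and only if the extension
\[1\to(\Z/2)^n\to\Aut(F)/[F,F]F^2\to\Out(F)\to 1\]
splits. By \cite[Theorem 2.2]{BVab} this happens exactly when $n-1$ is odd.

(4) Let $\varphi$ be such a homomorphism. By (3) it is not a standard embedding, so by Theorem \ref{ThmA} the images of transvections have finite order. Let $\rho\colon\Aut(F)\to\mathrm{GL}(m,\Z)$ be the induced action on $H_1(F_m,\Z)$. Fix a letter $a$. For $J\subset X\backslash\{a\}$ of cardinality $\lfloor(n-1)/2\rfloor$ set $M_J=\prod_{y\in J}\rho(R_y(a))$. These matrices can be simultaneously diagonalised, and we view their diagonals as vectors in $\C^m$ whose entries are roots of unity.

As in (\ref{conj}), for $J\ne J'$ the matrix $M_JM_{J'}^{-1}$ is conjugate to $M=\rho(R_y(a)R_z(a)^{-1})$, where $y,z$ are two fixed letters other than $a$. So the Gram matrix of our vectors has $m$ on the diagonal and $\mathrm{tr}\,M$ elsewhere. If $\mathrm{tr}\,M\ne m$, then its rank is at least $\binom{n-1}{\lfloor(n-1)/2\rfloor}-1>m$, which is impossible. Hence $\rho(R_y(a))=\rho(R_z(a))$.

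For a fourth letter $x$, the automorphism $R_x(y)$ commutes with $R_z(a)$, while $R_y(a)R_x(y)R_y(a)^{-1}=R_x(y)R_x(a)$. Therefore $\rho(R_x(a))=1$. The kernel of $\Out(F_m)\to\mathrm{GL}(m,\Z)$ is torsion free \cite{BT}, so $\varphi$ kills $R_x(a)$. The normal closure of a transvection has index $2$ in $\Out(F_n)$, and (4) follows.
\end{proof}

\end{document}
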